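\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Random real hypersurfaces]{Random real hypersurfaces: local topology and universality of the Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the zero set in $\RP^n$ of the Kostlan polynomial
$$
P_d(X)=\sum_{|\alpha|=d}\xi_\alpha\binom d\alpha^{1/2}X^\alpha ,
$$
whose coefficients $\xi_\alpha$ are independent copies of an arbitrary real random variable of mean zero and variance one, for example a random sign.

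We prove that each Betti number of this set, divided by $d^{n/2}$, converges in every $L^p$ as $d\to\infty$. The limit is a positive constant that does not depend on the law of the coefficients. The same holds for the number of components diffeomorphic to a given closed hypersurface of $\R^n$.

The earlier theorems of Gayet--Welschinger and Nazarov--Sodin require Gaussian coefficients. Our main tool is a polylogarithmic bound on the local topology, which fails with superpolynomially small probability even when the coefficients are discrete.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a real polynomial is what its real zero set looks like. In one variable this means counting real roots. In several variables it is the subject of the first part of Hilbert's sixteenth problem, and the simplest invariants are the number of connected components and the higher Betti numbers. In $\RP^n$ and in degree $d$, their largest possible sum has order $d^n$.

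To describe the typical hypersurface, one takes independent random variables $\xi_\alpha$ and sets
\begin{equation}\label{def:P}
P_d(X_0,\dots,X_n)=\sum_{\alpha_0+\dots+\alpha_n=d}c_\alpha\xi_\alpha X^\alpha,\qquad Z_d=\{P_d=0\}\subset\RP^n .
\end{equation}
Two choices of weights are classical:
\begin{itemize}
\item The Kac weights $c_\alpha=1$.
\item The Kostlan weights $c_\alpha=\big(d!/(\alpha_0!\cdots\alpha_n!)\big)^{1/2}$. With Gaussian $\xi_\alpha$, they make the law of $P_d$ invariant under rotations.
\end{itemize}

For $n=1$, the Gaussian Kostlan polynomial has exactly $\sqrt d$ real roots on average \cite{EK}. From now on we fix $n\ge2$. We write $b_i$ for the $i$th Betti number over a fixed field, and $b=\sum_ib_i$. For a closed connected smooth hypersurface $\Sigma\subset\R^n$, let $N_\Sigma(Z_d)$ be the number of components of $Z_d$ on which $\nabla P_d$ does not vanish and which are diffeomorphic to $\Sigma$. The order of magnitude of these quantities was found in \cite{GWlow,GWup}.

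\begin{theorem}[Gayet--Welschinger, 2014 and 2016]\label{t.gw}
For the Kostlan polynomial with iid standard Gaussian $\xi_\alpha$, we have $\E b(Z_d)=O(d^{n/2})$. Moreover, for every $\Sigma$ as above,
$$\liminf_{d\to\infty}d^{-n/2}\,\E N_\Sigma(Z_d)>0 .$$
\end{theorem}

For the number of components there is a law of large numbers \cite{NS}.

\begin{theorem}[Nazarov--Sodin, 2016]\label{t.ns}
For the Kostlan polynomial with iid standard Gaussian $\xi_\alpha$, the ratio $b_0(Z_d)/d^{n/2}$ converges in $L^1$ to a positive constant.
\end{theorem}

Sarnak and Wigman \cite{SW} developed the method of \cite{NS} to count components by topological type. Wigman \cite{W} obtained local asymptotics for the higher Betti numbers. These do not determine the global asymptotics, because large components may contribute. All of this work concerns Gaussian fields.

For other coefficient laws, the known results are of the following kinds.
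\begin{itemize}
\item In one variable, universality for the real roots of Kostlan polynomials was established by Bleher--Di \cite{BD}, Tao--Vu \cite{TV} and Flasche--Kabluchko \cite{FK}. Nguyen--Vu \cite{NV} gave a general framework, and Do--Nguyen--Vu \cite{DNV} treated random orthonormal polynomials.
\item In several variables, universality of the expected \emph{volume} of the zero set was proved by Angst--Pham--Poly \cite{APP} for trigonometric polynomials and by Kabluchko--Sartori--Wigman \cite{KSW} for band-limited functions.
\item Closest to our subject, Sartori \cite{S} proved universality of the expected number of nodal domains of random spherical harmonics on $\mathbb S^2$.
\end{itemize}

A Laplace eigenfunction has no very small nodal domains, by the Faber--Krahn inequality. A polynomial can have many. For large $N$, the function $y^2-e^{-N^2}\sin(Nx)$ is extremely close to $y^2$ on any fixed complex ball, yet it has order $N$ ovals in a unit square, and so do its Taylor polynomials of high degree. For Gaussian coefficients, the Kac--Rice formula shows that such clusters do not affect the expectation. For discrete coefficients that formula is unavailable, and $Z_d$ may be singular with positive probability. As far as we know, even the order of magnitude of $\E b_0(Z_d)$ was open for plane curves with random signs.

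We show that the Gaussian asymptotics hold in general. Throughout the paper the $\xi_\alpha$ are real and independent, their laws may depend on $\alpha$ and $d$, and
\begin{equation}\label{cond:xi}
\E\xi_\alpha=0,\qquad \E\xi_\alpha^2=1,\qquad \lim_{M\to\infty}\sup_{d,\alpha}\E\,\xi_\alpha^2\mathbf 1_{|\xi_\alpha|>M}=0 .
\end{equation}
The last condition is automatic for copies of one random variable. It also holds if the $(2+\ep)$ moments are uniformly bounded.

\begin{theorem}\label{t.main}
There are constants $\nu_0,\dots,\nu_{n-1}\in(0,\infty)$, depending only on $n$ and on the field, with the following property. If $P_d$ is a Kostlan polynomial whose coefficients satisfy \eqref{cond:xi}, then for $0\le i\le n-1$,
$$
\E b_i(Z_d)=\nu_i\,d^{n/2}+o(d^{n/2}).
$$
Moreover, $b_i(Z_d)/d^{n/2}\to\nu_i$ in $L^p$ for every $1\le p<\infty$.
\end{theorem}

\begin{theorem}\label{t.types}
For each closed connected smooth hypersurface $\Sigma\subset\R^n$ there is a constant $\nu_\Sigma\in(0,\infty)$, depending only on $\Sigma$, such that under the hypothesis of Theorem \ref{t.main},
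$$N_\Sigma(Z_d)/d^{n/2}\to\nu_\Sigma\quad\text{in $L^p$ for every $1\le p<\infty$.}$$
\end{theorem}

\begin{remark}
The constant $\nu_0$ is the one in Theorem \ref{t.ns}. Theorem \ref{t.main} accounts for all components, including the large and the singular ones. In the Gaussian case it therefore supplies the global limit left open in \cite{W}. We do not obtain a rate of convergence.
\end{remark}

A smooth plane curve of degree $d$ can have $(d-1)(d-2)/2+1$ components. Theorem \ref{t.main} and Markov's inequality show that very few choices of signs come near this number.

\begin{corollary}
Choose the signs in
$$\sum_{j+k+l=d}\pm\sqrt{\frac{d!}{j!\,k!\,l!}}\;X_0^jX_1^kX_2^l=0$$
independently and uniformly. The expected number of components of this curve in $\RP^2$ is $(\nu_0+o(1))d$. For all $\ep,A>0$, the probability of having more than $d^{1+\ep}$ components is $O(d^{-A})$.
\end{corollary}

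Our local estimate is not specific to the Kostlan weights. Littlewood and Offord \cite{LO} proved that most polynomials of degree $d$ in one variable with coefficients $\pm1$ have $O(\log^2d)$ real roots. We obtain an analogue in several variables, with an exponent that we do not expect to be optimal.

\begin{theorem}\label{t.kac}
Let $P_d$ have the Kac weights and coefficients satisfying \eqref{cond:xi}. For every $A>0$ there is a constant $C$ such that
$$\P\big(b(Z_d)>C(\log d)^{3n}\big)\le Cd^{-A}\qquad(d\ge2).$$
\end{theorem}

\section{Local topology of random hypersurfaces}\label{s.local}

The global theorems rest on three local ones. The space $\RP^n$ is the union of the $n+1$ cubes $\{|X_j|\le|X_k|\text{ for all }j\}$, $0\le k\le n$, whose interiors are disjoint. Both families of weights are symmetric in the variables, so we work in the cube $k=0$. We identify it with $[-1,1]^n$ and write
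$$
f(y)=P_d(1,y)=\sum_{|\alpha|\le d}c_\alpha\xi_\alpha y^\alpha,\qquad \alpha=(\alpha_1,\dots,\alpha_n),\quad \alpha_0=d-|\alpha| .
$$

For a locally compact set $S$ we define $b_i(S)=\dim H_c^i(S)$, using cohomology with compact supports. For compact semialgebraic sets these are the usual Betti numbers. A \emph{box} is a product of compact intervals. Its faces include its vertices and the box itself, and $\tau^\circ$ denotes the relative interior of a face $\tau$. We measure the topology in a box $\sigma$ by
$$
T(\sigma)=\sum_{\tau\text{ a face of }\sigma}b(Z_d\cap\tau^\circ).
$$

The first result allows arbitrary real weights. Fix $C_0>0$, and consider a box and a polydisc
$$
\sigma=\prod_{i=1}^n[x_i,x_i+h_i]\subset[-1,1]^n,\qquad \Delta=\{y\in\C^n:|y_i-x_i|\le 8nh_i\text{ for all }i\},
$$
where $d^{-C_0}\le h_i\le1$.

\medskip
{\bf Dominant Monomial Condition D.} There is a multi-index $\beta$ with $|\beta|\le d-\sqrt d$ such that $c_\beta y^\beta$ has no zero in $\Delta$ and the following hold.
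\begin{enumerate}[(i)]
\item {\it Domination:} $|c_\alpha y^\alpha|\le d^{C_0}|c_\beta y^\beta|$ for all $\alpha$ and all $y\in\Delta$.
\item {\it Neighboring weights:} $|c_{\beta+je_i}|\ge d^{-C_0j}|c_\beta|$ for $1\le i\le n$ and $1\le j\le\sqrt d$, where $e_1,\dots,e_n$ is the standard basis.
\end{enumerate}

\begin{theorem}[Overcrowding]\label{t.over}
Assume \eqref{cond:xi} and Condition {\bf D}. For every $A>0$ there is a constant $C$, independent of $d$, $\sigma$ and the weights, such that
$$\P\big(T(\sigma)>C(\log d)^{2n}\big)\le Cd^{-A}.$$
\end{theorem}

For the Kostlan weights the natural scale is $d^{-1/2}$. Away from the origin, where only a few coefficients matter, the logarithms can be removed.

\begin{theorem}[Local moments]\label{t.mom}
Assume the hypothesis of Theorem \ref{t.main}. Let $\sigma=x+[0,h]^n\subset[-1,1]^n$ with $d^{-1}\le h\le d^{-1/2}$. For each $p\ge1$ there is a constant $C_p$, independent of $d$ and $\sigma$, such that
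$$
\|T(\sigma)\|_{L^p}\le\begin{cases}C_p(\log d)^{2n}&\text{for all }x,\\ C_p&\text{if }|x|\ge d^{-1/4}.\end{cases}
$$
\end{theorem}

To describe the local limit, for $x\in[-1,1]^n$ put
$$
\langle u,v\rangle_x=\frac{(1+|x|^2)\,u\cdot v-(x\cdot u)(x\cdot v)}{(1+|x|^2)^2}.
$$
The dot product is bilinear, also on $\C^n$. The eigenvalues of this form lie in $[(n+1)^{-2},1]$. Write it as $L_xu\cdot L_xv$ with $L_x$ positive definite, and let
\begin{equation}\label{def:psi}
\psi_x(u)=\sum_{\alpha}\gamma_\alpha\frac{(L_xu)^\alpha}{\sqrt{\alpha!}},
\end{equation}
where the $\gamma_\alpha$ are iid real standard Gaussians. This random entire function has covariance $\exp\langle u,v\rangle_x$.

\begin{theorem}[Local universality]\label{t.loc}
Assume the hypothesis of Theorem \ref{t.main}. Fix $R\ge1$ and distinct points $x,x'\in(-1,1)^n\setminus\{0\}$. Let $Q_d=x_d+[0,\ell_d]^n$ and $Q'_d=x'_d+[0,\ell_d]^n$, where $x_d\to x$, $x_d'\to x'$ and $\ell_d\sqrt d\to R$. Then
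$$\big(b_i(Z_d\cap Q_d^\circ),\ b_i(Z_d\cap (Q_d')^\circ)\big)$$
converges in law to a pair of independent random variables, distributed as $b_i(\{\psi_x=0\}\cap(0,R)^n)$ and $b_i(\{\psi_{x'}=0\}\cap(0,R)^n)$. The analogous statement holds for the numbers of components counted by $N_\Sigma$ that lie in the open cubes.
\end{theorem}

\section{Proof ideas and innovations}

The method starts from the anti-concentration argument of Do, Nguyen and Vu \cite{DNV}. They keep only the randomness of a short block of coefficients, which multiply polynomials of low degree. By the Remez inequality, a nontrivial combination of these polynomials is very small only on a set of tiny measure. Averaging over the point of evaluation then gives a small ball probability $O(d^{-A})$ for every $A$, with no arithmetic information about the coefficients. In one variable, Jensen's formula turns this into a bound for the local number of roots, and the degree bound handles the exceptional event.

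We apply this idea to critical points, which control Betti numbers through Morse theory. There are two obstacles.

First, the equations $\partial_1F=\dots=\partial_nF=0$ are dependent. We take $F$ to be $f$ divided by its dominant monomial. Then $F$ contains a short random polynomial $g$ in the single variable $u_i$, which does not affect the other partial derivatives. On a slice $u_i=w$, it only shifts the critical values by $g(w)$. Yomdin's quantitative Sard theorem \cite{Y} and the Remez argument then show that the complex set where $\nabla F$ is very small has coordinate projections of tiny area. A decoupling of partial derivatives, by a different mechanism, also underlies Poonen's Bertini theorem over finite fields \cite{P}.

Second, growth bounds do not control the number of solutions of an analytic system \cite{CS}, so Jensen's formula has no direct analogue. They do control a coarse count that ignores small oscillations \cite{BPPPSS}, but small oscillations are exactly what we must count. Lemma \ref{l.count} provides the substitute: if the projections above have tiny area, then $F$ has no more critical points than B\'ezout's theorem allows for a Taylor polynomial of low degree. Its proof uses the classical length--area method.

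Once Theorem \ref{t.over} is known, a transversality estimate with a small power saving gives Theorem \ref{t.mom}. Combining transversality with approximation in low degree is an idea of Yomdin and Donaldson \cite{Y,D}, used for Gaussian Kostlan polynomials by Diatta and Lerario \cite{DL}. The passage from local to global follows the scheme of \cite{NS}. We use an exact sequence to retain the contribution of the large components.

\textbf{Organization.} Section \ref{s.tech} contains the preliminary estimates. Theorem \ref{t.over} is proved in Section \ref{s.over}, and Theorems \ref{t.mom} and \ref{t.loc} in Section \ref{s.mom}. Section \ref{s.main} deduces Theorems \ref{t.main} and \ref{t.types}, and Section \ref{s.kac} deduces Theorem \ref{t.kac}.

\textbf{Notations.} We take $d$ sufficiently large, and write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$. Constants may depend on $n$, on the rate in \eqref{cond:xi}, and on fixed parameters such as $A,C_0,p$. They never depend on $d$ or on the box. The closed ball of radius $r$ about the origin of $\C^m$ is $B_r$. A rational function has \emph{degree at most $d$ on a set} if it is a quotient of two polynomials of degree at most $d$ and the denominator has no zero on that set. For a face $\tau$, the gradient along $\tau$ is $\nabla_\tau$. A solution of $\nabla F=a$ is \emph{nondegenerate} if the Hessian of $F$ is invertible there.

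\section{Several technical estimates}\label{s.tech}

Let $\xi_\alpha'$ be an independent copy of $\xi_\alpha$. The variables $(\xi_\alpha-\xi'_\alpha)^2$ are uniformly integrable and have mean $2$. Hence there is $\kappa\in(0,1)$ such that, for all $d$ and $\alpha$,
\begin{equation}\label{e.kappa}
\P\big(\kappa\le|\xi_\alpha-\xi_\alpha'|\le1/\kappa\big)\ge\kappa .
\end{equation}

\subsection{Anti-concentration}
We use an elementary inequality of Remez type in the plane.

\begin{lemma}\label{l.remez}
Let $M\ge1$ and $0<\rho\le1$. If a complex polynomial $p$ of degree at most $J$ has a coefficient of modulus at least $\lambda>0$, then $|p(y)|\ge\lambda(\rho/4M)^J$ for all $|y|\le M$ outside at most $J$ discs of radius $\rho$.
\end{lemma}

\begin{proof}
Write $p(y)=a\prod_k(y-r_k)$, so that $\lambda\le|a|\prod_k(1+|r_k|)$. If $|y|\le M$ and $|y-r_k|\ge\rho$, then $|y-r_k|\ge(1+|r_k|)\rho/(4M)$. This follows by considering $|r_k|\le2M$ and $|r_k|>2M$ separately. Now multiply over $k$.
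\end{proof}

The next lemma is a two-point version of the anti-concentration lemma of \cite{DNV}.

\begin{lemma}[Anti-concentration]\label{l.anti}
Given $A,C_0>0$, there are $K_1,K_2>0$ such that the following holds with $J=\lceil K_1\log d\rceil$ and $\delta=\exp(-K_2\log^2d)$. Let
$$g(w)=\sum_{j=1}^J a_j\xi_j(x+hw)^j,$$
where $|x|\le1$, $d^{-C_0}\le h\le1$, $|a_j|\ge d^{-C_0j}$, and the $\xi_j$ are independent and satisfy \eqref{e.kappa}. Then, with integration over complex $w,w'$,
$$
\iint_{|w|,|w'|\le3n}\ \sup_{\zeta\in\C}\P\big(|g(w)-g(w')-\zeta|\le\delta\big)\,dw\,dw'\ll d^{-A}.
$$
\end{lemma}

\begin{proof}
Denote the integrand by $\mathcal L(w,w')$. Let $\hat g$ be $g$ minus an independent copy of $g$. Then
$$\mathcal L(w,w')^2\le\P\big(|\hat g(w)-\hat g(w')|\le2\delta\big).$$
Choose $K_1$ so that $(1-\kappa)^J\le d^{-2A}$. Outside an event of probability $d^{-2A}$, some $|\xi_j-\xi_j'|$ is at least $\kappa$.

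Fix such an outcome and fix $w'$. As a polynomial in $y=x+hw$, the difference $\hat g(w)-\hat g(w')$ has a coefficient of modulus at least $\lambda=\kappa d^{-C_0J}$. Apply Lemma \ref{l.remez} with $M=4n$ and $\rho=hd^{-A-1}$. For large $K_2$ we have $2\delta<\lambda(\rho/16n)^J$. So the set of $|w|\le 3n$ with $|\hat g(w)-\hat g(w')|\le2\delta$ has area at most $\pi Jd^{-2A-2}$. Fubini's theorem gives $\iint\mathcal L^2\ll d^{-2A}$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Near-critical values}
We quote the following result, which is Donaldson's form of an estimate of Yomdin.

\begin{theorem}[\cite{D}, see also \cite{Y}]\label{t.don}
There are constants $C,\nu$, depending only on $k$, with the following property. Let $G$ be a real polynomial of degree at most $D$ on $\R^k$, where $D\ge1$, and put $S(\theta)=\{v:|v|\le1,\ G(v)\le1+\theta\}$. For arbitrarily small $\theta>0$, the set $S(0)$ can be divided into at most $CD^\nu$ pieces so that any two points of one piece are joined in $S(\theta)$ by a path of length at most $CD^\nu$.
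\end{theorem}

\begin{lemma}\label{l.sard}
There is $C_1=C_1(n)$ with the following property. Let $B\subset\C^m$, $0\le m\le n$, be a closed ball of radius at most $3n$, and let $F$ be rational of degree at most $d$ on $B$. For every $\ep>0$, the set $\{F(u):u\in B,\ |\nabla F(u)|\le\ep\}$ is covered by at most $d^{C_1}$ closed discs of radius $d^{C_1}\ep$.
\end{lemma}

\begin{proof}
This is trivial if $B$ is a point. Otherwise write $F=p/q$, rescale $B$ to the unit ball of $\R^{2m}$, and apply Theorem \ref{t.don} to the polynomial
$$G=1+|q\nabla p-p\nabla q|^2-\ep^2|q|^4 .$$
The set $S(0)$ corresponds to $\{|\nabla F|\le\ep\}$. For small $\theta$ we have $|\nabla F|\le2\ep$ on $S(\theta)$. Integrating $\nabla F$ along the paths bounds the oscillation of $F$ on each piece.
\end{proof}

\subsection{Counting critical points}
We use B\'ezout's inequality in the following form: the number of isolated solutions of $k$ polynomial equations in $\C^k$ is at most the product of their degrees \cite{F}.

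\begin{lemma}[Counting]\label{l.count}
There is $A_0=A_0(n)$ with the following property. Let $1\le m\le n$ and $t\ge1$. Let $F$ be rational of degree at most $d$ on $B_{8n}\subset\C^m$, with $|F|\le e^t$ there. Suppose that each coordinate projection of
$$U=\{u\in B_{3n}:|\nabla F(u)|\le e^{-t}\}$$
has area at most $d^{-A_0}$. Then for $|a|<e^{-t}/2$, the equation $\nabla F(u)=a$ has $O(t^m)$ nondegenerate solutions with $|u|<n$.
\end{lemma}

\begin{proof}
By Cauchy's estimates, the Taylor polynomial $\Psi$ of the map $\nabla F$ of some order $1\le D\ll t$ satisfies
$$|\Psi-\nabla F|\le e^{-t}/(6n)\quad\text{on }B_{3n}.$$
If $D>d$, B\'ezout's inequality already gives the bound $(2d)^m\ll t^m$. So assume $D\le d$, and let
$$
X=\big\{(u,s)\in\C^m\times\C:\ |u|<3n,\ |s|<3n,\ (1-s)\nabla F(u)+s\Psi(u)=a\big\}.
$$
Nondegenerate solutions persist when $a$ is moved slightly. By Sard's theorem we may therefore assume that $a$ is a regular value both of $\Psi$ and of the map defining $X$. Then $X$ is a smooth complex curve. Note that $u\in U$ whenever $(u,s)\in X$.

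\emph{Area.} After clearing denominators, $X$ is given by $m$ equations of degree at most $4d$. Let $\zeta$ be one of the coordinates $u_1,\dots,u_m,s$. On the union of the components of $X$ where $\zeta$ is not constant, it takes each value at most $N=(4d)^m$ times, by B\'ezout's inequality.

Give $X$ the metric induced from $\C^{m+1}$, and let $|\zeta'|$ be the norm of the differential of $\zeta$ on $X$. The integral $\int_X|\zeta'|^2$ is the area of $\zeta(X)$ counted with multiplicity, and $\sum_\zeta|\zeta'|^2=1$. Therefore
$$\operatorname{area}(X)\ll N,\qquad \int_X|u_i'|^2\le Nd^{-A_0}.$$
By the Cauchy--Schwarz inequality, $\int_X\sum_i|u_i'|\ll Nd^{-A_0/2}$.

\emph{Length.} The function $\chi=\max(|u|,|s|)$ is $1$-Lipschitz. If $A_0$ is large, the coarea formula gives $\rho\in(2n,3n)$ such that the compact semialgebraic set $\Gamma=X\cap\{\chi=\rho\}$ has dimension at most one and
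\begin{equation}\label{e.length}
\sum_{i=1}^m\operatorname{length}\big(u_i(\Gamma)\big)\le\int_\Gamma\sum_{i=1}^m|u_i'|<\frac12 .
\end{equation}
Let $Y$ be a connected component of $X\cap\{\chi<\rho\}$. Then $\overline Y\setminus Y\subset\Gamma$. By the open mapping theorem, $u_i(Y)$ is either a point or a bounded domain whose boundary lies in $u_i(\Gamma)$. The diameter of a bounded plane domain is at most the length of its boundary, as one sees by projecting onto a line. So \eqref{e.length} shows that $u$ varies by less than $1/2$ on $Y$.

\emph{Degree.} Suppose that $Y$ contains a point with $|u|<n$. Then $|u|<2n$ on $\overline Y$, and so $|s|=\rho$ on $\overline Y\setminus Y$. Thus the holomorphic map $s:Y\to\{|s|<\rho\}$ is proper. It is not constant, since $\C^{m+1}$ contains no compact curve. Hence it is a finite branched covering. It is unramified over $s=1$, because $a$ is a regular value of $\Psi$. So $Y$ has at most as many points over $s=0$ as over $s=1$.

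Sum over these components $Y$. The points over $s=0$ include all the solutions to be counted. The points over $s=1$ are distinct isolated solutions of $\Psi=a$, and there are at most $D^m$ of those.
\end{proof}

\subsection{Bounds for Betti numbers}
Let $S$ be a locally compact semialgebraic set and $S'\subset S$ a closed semialgebraic subset. The long exact sequence of cohomology with compact supports gives
\begin{equation}\label{e.les}
|b(S)-b(S\setminus S')|\le b(S'),\qquad |b_i(S)-b_i(S\setminus S')|\le b(S').
\end{equation}
Suppose that $S$ is a locally closed union of open cells $\tau^\circ$ of a decomposition into boxes. Removing cells in order of increasing dimension, we get
\begin{equation}\label{e.sub}
b(Z_d\cap S)\le\sum_{\tau^\circ\subset S}b(Z_d\cap\tau^\circ).
\end{equation}
Since $b(Z_d\cap\tau^\circ)\le b(Z_d\cap\tau)+b(Z_d\cap\partial\tau)$, induction on the dimension also gives
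\begin{equation}\label{e.closed}
T(\sigma)\ll\max_{\tau\text{ a face of }\sigma}b(Z_d\cap\tau).
\end{equation}
These inequalities hold equally for the zero set of any polynomial.

We need three standard facts about a box $\sigma$ of dimension at most $n$.

\begin{itemize}
\item \emph{Milnor's bound} \cite{M}. The zero set in $\sigma$ of a polynomial of degree at most $D$, where $D\ge1$, has total Betti number $O(D^n)$. In particular, we always have
\begin{equation}\label{e.trivial}
T(\sigma)\ll d^n .
\end{equation}

\item \emph{Stability.} For a smooth function $F$ put
$$\mu(F,\sigma)=\min_{\tau\text{ a face of }\sigma}\ \min_{\tau}\big(|F|+|\nabla_\tau F|\big).$$
Suppose that $G$ is smooth and $|F-G|+|\nabla F-\nabla G|<\mu(F,\sigma)$ on $\sigma$. Along the segment from $F$ to $G$, the value $0$ stays regular on every face. By Thom's first isotopy lemma \cite{GM}, a homeomorphism of $\sigma$ that preserves every face carries $\{F=0\}$ to $\{G=0\}$. Corresponding components in $\sigma^\circ$ are diffeomorphic, by Ehresmann's theorem.

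\item \emph{Morse inequality} \cite{GM,H}. Suppose that every critical point of a smooth function $G$ on an open face of $\sigma$ is nondegenerate and is not critical for a larger face. Vertices count as critical points. If $\lambda$ is not a critical value, then $b(\{G\le\lambda\}\cap\sigma)$ is at most the total number of these critical points.
\end{itemize}

The last fact also controls singular zero sets.

\begin{lemma}\label{l.morse}
Let $F$ be a real rational function with no pole on a box $\sigma$, and let $N\ge1$. Suppose that for every face $\tau$ of positive dimension and all sufficiently small $a$, the equation $\nabla_\tau F=a$ has at most $N$ nondegenerate solutions in $\tau$. Then $b(\{F=0\}\cap\sigma)\ll N$.
\end{lemma}

\begin{proof}
All sets below are taken inside $\sigma$. The compact semialgebraic set $Z=\{F=0\}$ is a retract of a neighborhood, and this neighborhood contains $\{|F|\le3\eta\}$ for some $\eta>0$. By the theorems of Sard and Fubini, $G(u)=F(u)-a\cdot u$ satisfies the hypothesis of the Morse inequality for almost every $a$. Take such an $a$ so small that $|G-F|\le\eta$ and $G$ has at most $3^nN$ critical points. Choose $\lambda\in[\eta,2\eta]$ so that $\pm\lambda$ are not critical values.

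Then $Z\subset\{|G|\le\lambda\}\subset\{|F|\le3\eta\}$, so $Z$ is a retract of $\{|G|\le\lambda\}$. By the Mayer--Vietoris sequence,
\[
b(Z)\le b(\{|G|\le\lambda\})\le b(\{G\le\lambda\})+b(\{-G\le\lambda\})+1\ll N.\qedhere
\]
\end{proof}

\subsection{The rescaled Kostlan polynomial}
Here we take the Kostlan weights, so that $\E f(y)f(y')=(1+y\cdot y')^d$. For $x\in[-1,1]^n$ put $\omega=1+|x|^2$ and
$$
f_x(u)=\frac{\omega^{d/2}f(y)}{(1+x\cdot y)^d}=\sum_\alpha\xi_\alpha\varphi_\alpha(u),\qquad y=x+\frac u{\sqrt d}.
$$

\begin{lemma}[Covariance, boundedness and delocalization]\label{l.kernel}
Fix $r>0$. Uniformly in $x\in[-1,1]^n$ and $u,v\in B_r$,
\begin{equation}\label{e.cov}
K_x(u,v):=\sum_\alpha\varphi_\alpha(u)\varphi_\alpha(v)=\exp\langle u,v\rangle_x+O(d^{-1/2}),
\end{equation}
and
\begin{equation}\label{e.sup}
\max_\alpha\sup_{B_r}|\varphi_\alpha|\ll1,\qquad \E\sup_{B_r}|f_x|^2\ll1 .
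\end{equation}
If $|x|\ge d^{-1/4}$ and $u\in B_r$ is real, then
\begin{equation}\label{e.deloc}
\max_\alpha\big(|\varphi_\alpha(u)|+|\nabla\varphi_\alpha(u)|\big)\ll d^{-1/16}.
\end{equation}
\end{lemma}

\begin{proof}
A direct computation gives
$$
K_x(u,v)=\left(1+\frac{\omega\,u\cdot v-(x\cdot u)(x\cdot v)}{d\,(\omega+x\cdot u/\sqrt d)(\omega+x\cdot v/\sqrt d)}\right)^d,
$$
which implies \eqref{e.cov}. We have $\E|f_x(u)|^2=\sum_\alpha|\varphi_\alpha(u)|^2=K_x(u,\bar u)$. So \eqref{e.sup} follows from \eqref{e.cov} on $B_{2r}$ and the mean value inequality.

Now let $|x|\ge d^{-1/4}$ and let $u\in B_{r+1}$ be real. The numbers
$$\varphi_\alpha(u)^2/K_x(u,u)=c_\alpha^2y^{2\alpha}(1+|y|^2)^{-d}$$
form a multinomial distribution. For some $j$ we have $|y_j|\gg d^{-1/4}$, and the $j$th marginal is then binomial with variance $\gg d^{1/2}$. Its atoms are $O(d^{-1/4})$, so $|\varphi_\alpha(u)|\ll d^{-1/8}$. The second derivatives of $\varphi_\alpha$ are bounded, by \eqref{e.sup} and Cauchy's estimates. A difference quotient with step $d^{-1/16}$ now gives the bound on the gradient.
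\end{proof}

\begin{lemma}\label{l.dom}
For the Kostlan weights, the cubes in Theorem \ref{t.mom} satisfy Condition {\bf D}, with $C_0$ depending only on $n$.
\end{lemma}

\begin{proof}
Put $p_0=1/\omega$ and $p_j=x_j^2/\omega$ for $1\le j\le n$. Let $\beta_j=\lfloor dp_j\rfloor$ if $|x_j|\ge16n/\sqrt d$, and $\beta_j=0$ otherwise. Then $y^\beta$ has no zero in $\Delta$. Also $0\le dp_j-\beta_j\ll1$ for $j\ge1$, so that
$$d/(n+1)\le dp_0\le\beta_0\le dp_0+O(1).$$
In particular $|\beta|\le d-\sqrt d$. Part (ii) of the condition follows from
$$
\frac{c_{\beta+je_i}^2}{c_\beta^2}=\frac{\beta_0!}{(\beta_0-j)!}\cdot\frac{\beta_i!}{(\beta_i+j)!}\ge d^{-j}.
$$

For part (i), write $y\in\Delta$ as $x+u/\sqrt d$ with $|u_j|\le8n$. Expanding the logarithms to first order gives
$$
\log\left|\frac{y^\beta}{x^\beta}\right|=\frac{\sqrt d\,\operatorname{Re}(x\cdot u)}{\omega}+O(1)=d\log\left|\frac{1+x\cdot y}{\omega}\right|+O(1).
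$$
Here we used that $|u_j/(x_j\sqrt d)|\le1/2$ and $\beta_j\le dx_j^2$ when $|x_j|\ge16n/\sqrt d$, while $\sqrt d\,x_ju_j=O(1)$ for the other indices. By \eqref{e.sup},
$$|c_\alpha y^\alpha|=|\varphi_\alpha(u)|\,\omega^{-d/2}|1+x\cdot y|^d\ll\omega^{d/2}|y^\beta/x^\beta| .$$
Finally, Stirling's formula gives
$$
c_\beta^2x^{2\beta}\omega^{-d}=d!\prod_{j=0}^n\frac{p_j^{\beta_j}}{\beta_j!}\gg d^{-n-1}\exp\Big(-\sum_{j:\,\beta_j>0}\beta_j\log\frac{\beta_j}{dp_j}\Big)\gg d^{-n-1},
$$
because the terms of the sum with $j\ge1$ are nonpositive and the term with $j=0$ is $O(1)$. The last two displays prove (i).
\end{proof}

\section{Proof of the overcrowding estimate, Theorem \ref{t.over}}\label{s.over}

The proof has three steps.
\begin{itemize}
\item Step 1: divide by the dominant monomial, and isolate a random polynomial in each single variable.
\item Step 2: show that the set of near-critical points has projections of small area.
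\item Step 3: count critical points and apply Morse theory.
\end{itemize}

\subsection{Step 1: Normalization}
Increasing $A$, we may assume that $A\ge A_0$. Put
$$F(u)=\frac{f(y)}{c_\beta y^\beta},\qquad y_i=x_i+h_iu_i .$$
The box $\sigma$ becomes $[0,1]^n$, and the zero set is unchanged. On the polydisc $\{\max_i|u_i|\le8n\}$, the function $F$ is rational of degree at most $d$, and
\begin{equation}\label{e.Fbound}
|F|\le d^{C_0}\sum_\alpha|\xi_\alpha| .
\end{equation}

Fix a face of $[0,1]^n$ of dimension $m\ge1$. Freeze the coordinates that are constant on this face, and regard $F$ as a function of the other $m$ complex variables. Gradients and balls now refer to these variables.

Take $J$ and $\delta$ from Lemma \ref{l.anti}, applied with the exponent $A'=3A+4C_1$. For a free variable $u_i$, the terms with $\alpha=\beta+je_i$, $1\le j\le J$, give a decomposition
\begin{equation}\label{e.split}
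F(u)=g(u_i)+H(u),\qquad g(w)=\sum_{j=1}^J\frac{c_{\beta+je_i}}{c_\beta}\,\xi_{\beta+je_i}(x_i+h_iw)^j .
\end{equation}
The function $H$ is rational of degree at most $d$ and is independent of $g$. By part (ii) of Condition {\bf D}, Lemma \ref{l.anti} applies to $g$.

\subsection{Step 2: The near-critical set}
Let $t=K\log^2d$ and $\ep=e^{-t}$, where the constant $K$ is so large that $4d^{C_1}\ep\le\delta$. Let $U=\{u\in B_{3n}:|\nabla F(u)|\le\ep\}$.

\begin{lemma}\label{l.area}
With probability $1-O(d^{-A})$, the projection of $U$ to the $u_i$-plane has area at most $d^{-A}$.
\end{lemma}

\begin{proof}
Let $\nabla'$ be the gradient in the free variables other than $u_i$. By \eqref{e.split}, $\nabla'F=\nabla'H$. For $|w|\le3n$ set
$$V(w)=\{H(u):\ u\in B_{3n},\ u_i=w,\ |\nabla'H(u)|\le\ep\}.$$
This set depends only on $H$. A slice of a ball is a ball, so by Lemma \ref{l.sard} it is covered by $d^{C_1}$ discs of radius $d^{C_1}\ep$.

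Let $\mathcal R$ be the set of pairs $(w,w')$ with $|w|,|w'|\le3n$ such that
$$|g(w)+v-g(w')-v'|\le2d^{C_1}\ep\quad\text{for some }v\in V(w),\ v'\in V(w').$$
This condition is semialgebraic in $(w,w')$ and the coefficients, and hence measurable. Given $H$, it confines $g(w)-g(w')$ to at most $d^{2C_1}$ fixed discs of radius $4d^{C_1}\ep\le\delta$. Conditioning on $H$ and using Lemma \ref{l.anti}, we obtain
\begin{equation}\label{e.R}
\E\operatorname{vol}(\mathcal R)\ll d^{2C_1-A'}=d^{-3A-2C_1}.
\end{equation}

Now apply Lemma \ref{l.sard} to $F$ itself. It shows that $U$ is a union of at most $d^{C_1}$ compact sets, on each of which $F$ oscillates by at most $2d^{C_1}\ep$. Suppose that the projection of $U$ has area greater than $d^{-A}$. Then one of these sets has a projection $W$ of area greater than $d^{-A-C_1}$. If $u,u'$ lie in that set, then $H(u)\in V(u_i)$, $H(u')\in V(u'_i)$ and $|F(u)-F(u')|\le2d^{C_1}\ep$. Hence $W\times W\subset\mathcal R$, and $\operatorname{vol}(\mathcal R)>d^{-2A-2C_1}$. By \eqref{e.R} and Markov's inequality, this has probability $O(d^{-A})$.
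\end{proof}

\subsection{Step 3: Finishing the proof}
We have $\E\sum_\alpha|\xi_\alpha|\le(d+1)^n$. By \eqref{e.Fbound}, the bound $|F|\le e^t$ therefore holds on the polydisc with probability $1-O(d^{-A})$. Intersect this event with the events of Lemma \ref{l.area}, for all faces and all their free variables. There are $O(1)$ such events.

On the intersection, Lemma \ref{l.count} applies to every face of positive dimension. Since $[0,1]^m\subset\{|u|<n\}$, the hypothesis of Lemma \ref{l.morse} holds for $\sigma$ and each of its faces, with $N\ll t^n$. By \eqref{e.closed}, we conclude that $T(\sigma)\ll t^n\ll(\log d)^{2n}$. \qed

\section{Proof of Theorems \ref{t.mom} and \ref{t.loc}}\label{s.mom}

Both proofs use the following estimate.

\begin{lemma}[Transversality]\label{l.trans}
Let $x\in[-1,1]^n$ with $|x|\ge d^{-1/4}$, and let $0<\ell\le1$. For $d^{-1/16}\le\ep\le1$,
$$\P\big(\mu(f_x,[0,\ell]^n)\le\ep\big)\ll\ep^{1/n}.$$
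Moreover, for every $x\in[-1,1]^n$ and $R\ge1$, almost surely $\mu(\psi_x,[0,R]^n)>0$.
\end{lemma}

\begin{proof}
Fix a face $\tau$ of dimension $m$ and a point $u\in\tau$. Write
$$W=(f_x(u),\nabla_\tau f_x(u))=\sum_\alpha\xi_\alpha v_\alpha\in\R^{m+1}.$$
By \eqref{e.deloc}, $|v_\alpha|\ll\ep$. The corresponding vector for $\psi_x$ has covariance at least $cI$ for a constant $c>0$, because this is already true for the terms of \eqref{def:psi} with $|\alpha|\le1$. By \eqref{e.cov} and Cauchy's estimates, it follows that $\sum_\alpha(\theta\cdot v_\alpha)^2\gg|\theta|^2$ for $\theta\in\R^{m+1}$.

For real $|s|\le\kappa$, inequality \eqref{e.kappa} gives
$$|\E e^{\mathrm is\xi_\alpha}|^2=\E\cos\big(s(\xi_\alpha-\xi_\alpha')\big)\le1-\kappa^3s^2/3 .$$
Let $C$ be a large constant. If $|\theta|\le1/(C\ep)$, then $|\theta\cdot v_\alpha|\le\kappa$ for all $\alpha$, and so $|\E e^{\mathrm i\theta\cdot W}|\le e^{-c'|\theta|^2}$ with a constant $c'>0$. Esseen's inequality \cite[Lemma 7.17]{TVbook} yields
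\begin{equation}\label{e.ball}
\P(|W|\le C\ep)\ll\ep^{m+1}\int_{|\theta|\le1/(C\ep)}|\E e^{\mathrm i\theta\cdot W}|\,d\theta\ll\ep^{m+1}.
\end{equation}

Put $M=\ep^{-1/(2n)}$. By \eqref{e.sup}, the $C^2$ norm of $f_x$ on the cube exceeds $M$ with probability $O(\ep^{1/n})$. Fix an $(\ep/M)$-net of $\tau$ with $O((M/\ep)^m)$ points. If the $C^2$ norm is at most $M$ and $|f_x|+|\nabla_\tau f_x|\le\ep$ somewhere on $\tau$, then $|W|\le C\ep$ at a point of the net. By \eqref{e.ball}, this has probability $O(M^m\ep)=O(\ep^{1/2})$. Summing over the faces proves the first claim.

For $\psi_x$ the vector $W$ has a bounded density, so \eqref{e.ball} holds for all $\ep>0$. The same argument, with constants depending on $R$, proves the second claim on letting $\ep\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.mom}]
By Lemma \ref{l.dom}, we may apply Theorem \ref{t.over} with $A=np$. Together with \eqref{e.trivial}, it gives
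\begin{equation}\label{e.top}
\E\,T(\sigma)^p\,\mathbf 1_{T(\sigma)>C(\log d)^{2n}}\ll1 .
\end{equation}
This proves the first bound.

Suppose that $|x|\ge d^{-1/4}$, and let $1\le t\le t_0:=\lfloor(\log d)/16\rfloor$. By Lemma \ref{l.trans} and \eqref{e.sup}, with probability $1-O(e^{-t/n})$ we have
$$\mu\big(f_x,[0,h\sqrt d]^n\big)>e^{-t}\qquad\text{and}\qquad\sup_{B_{8n}}|f_x|\le e^t .$$
On this event, a Taylor polynomial of $f_x$ of degree $O(t)$ is within $e^{-t}$ of $f_x$ in $C^1$ on the cube. By stability we may replace $f_x$ with this polynomial. Milnor's bound and \eqref{e.closed} then give $T(\sigma)\le C't^n$. Thus
$$\P\big(T(\sigma)>C't^n\big)\ll e^{-t/n},\qquad1\le t\le t_0 .$$
Combining this with \eqref{e.top}, we obtain
\[
\E T(\sigma)^p\ll1+\sum_{t=1}^{t_0}(t+1)^{np}e^{-t/n}+(\log d)^{2np}e^{-t_0/n}\ll1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.loc}]
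By \eqref{e.sup} and Montel's theorem, the pairs $(f_{x_d},f_{x'_d})$ are tight for uniform convergence on each fixed complex ball. The covariances of each function converge, by \eqref{e.cov}. The cross covariances at real points tend to zero. Indeed, the correlation of $f(y)$ and $f(y')$ is
$$\left(\frac{1+y\cdot y'}{\sqrt{(1+|y|^2)(1+|y'|^2)}}\right)^d,$$
and the fraction has modulus less than one at $(y,y')=(x,x')$.

By \eqref{cond:xi} and \eqref{e.deloc}, Lindeberg's condition holds for the values at any finite set of real points. A holomorphic function is determined by its values at real points. So $(f_{x_d},f_{x_d'})$ converges in law to a pair of independent functions distributed as $\psi_x$ and $\psi_{x'}$. The convergence holds in $C^1$ on compact sets, and it persists after dilating the variable by the factor $\ell_d\sqrt d/R\to1$.

By Lemma \ref{l.trans} and stability, the quantities in the theorem are almost surely constant on a $C^1([0,R]^n)$ neighborhood of the limit. The continuous mapping theorem completes the proof.
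\end{proof}

\section{Proof of Theorems \ref{t.main} and \ref{t.types}}\label{s.main}

\begin{proof}[Proof of Theorem \ref{t.main}]
Fix an integer $R\ge1$, and put
$$h=\frac2{R\lceil2\sqrt d/R\rceil}.$$
Then $h\le d^{-1/2}$ and $h\sqrt d\to1$. Divide each of the $n+1$ copies of $[-1,1]^n$ into \emph{large} cubes $Q$ of side $Rh$, and each large cube into \emph{small} cubes $\sigma$ of side $h$. On a common facet of two copies, the change of coordinates is a signed permutation. It preserves the grids, so we obtain cell decompositions of $\RP^n$.

Call a small cube $x+[0,h]^n$ \emph{exceptional} if $|x|<d^{-1/4}$. There are $O(d^{n/2})$ small cubes, of which $O(d^{n/4})$ are exceptional. By \eqref{e.sub} and Theorem \ref{t.mom}, for every $p\ge1$,
\begin{equation}\label{e.Lp}
\|b(Z_d)\|_{L^p}\ll d^{n/2}+d^{n/4}(\log d)^{2n}\ll d^{n/2}.
\end{equation}

Let $\mathcal W$ be the union of the boundaries of the large cubes. It meets $O(d^{n/2}/R)$ small cubes. The same argument gives
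\begin{equation}\label{e.walls}
\limsup_{d\to\infty}d^{-n/2}\|b(Z_d\cap\mathcal W)\|_{L^2}\le C/R,
\end{equation}
with $C$ independent of $R$. The complement of $\mathcal W$ is the disjoint union of the open large cubes. So by \eqref{e.les},
\begin{equation}\label{e.add}
\Big|b_i(Z_d)-\sum_Qb_i(Z_d\cap Q^\circ)\Big|\le b(Z_d\cap\mathcal W).
\end{equation}

We evaluate the sum over the large cubes in one copy of $[-1,1]^n$. By \eqref{e.sub},
$$b_i(Z_d\cap Q^\circ)\le\sum_{\sigma\subset Q}T(\sigma).$$
For fixed $R$, the large cubes containing an exceptional small cube therefore contribute $o(d^{n/2})$ in $L^2$. For $x$ in the interior of any other large cube $Q$, put $Y_d(x)=b_i(Z_d\cap Q^\circ)$. Put $Y_d(x)=0$ elsewhere. By Theorem \ref{t.mom}, every moment of $Y_d(x)$ is bounded uniformly in $x$ and $d$.

Let $m_R(x)=\E\,b_i(\{\psi_x=0\}\cap(0,R)^n)$. Theorem \ref{t.loc} and uniform integrability show that, for almost every pair $(x,x')$,
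$$\E Y_d(x)\to m_R(x),\qquad\E Y_d(x)Y_d(x')\to m_R(x)m_R(x').$$
By bounded convergence, the mean of $\int Y_d$ tends to $\int m_R$ and its variance tends to zero. The remaining large cubes contribute exactly $(Rh)^{-n}\int Y_d$. Adding the $n+1$ copies, we get
$$
d^{-n/2}\sum_Qb_i(Z_d\cap Q^\circ)\ \longrightarrow\ \nu_i(R):=\frac{n+1}{R^n}\int_{[-1,1]^n}m_R(x)\,dx\quad\text{in }L^2 .
$$
Together with \eqref{e.walls} and \eqref{e.add}, this gives
$$\limsup_{d\to\infty}\big\|d^{-n/2}b_i(Z_d)-\nu_i(R)\big\|_{L^2}\le C/R .$$
It follows that $|\nu_i(R)-\nu_i(R')|\le C/R+C/R'$. Hence $\nu_i(R)$ has a finite limit $\nu_i$, and $d^{-n/2}b_i(Z_d)\to\nu_i$ in $L^2$. By \eqref{e.Lp}, the convergence holds in every $L^p$.

The numbers $\nu_i(R)$ are defined by the Gaussian functions $\psi_x$ alone, so $\nu_i$ does not depend on the laws of the coefficients. To see that $\nu_i>0$, we may thus take Gaussian coefficients. Apply Theorem \ref{t.gw} with $\Sigma=\mathbb S^{n-1}$ if $i\in\{0,n-1\}$, and with $\Sigma=\mathbb S^i\times\mathbb S^{n-1-i}$ otherwise. In each case $b_i(Z_d)\ge N_\Sigma(Z_d)$.
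\end{proof}

\begin{proof}[Proof of Theorem \ref{t.types}]
Let $N_\Sigma(Q)$ be the number of components counted by $N_\Sigma(Z_d)$ that lie in $Q^\circ$. The group $H^0_c$ counts compact components, so $N_\Sigma(Q)\le b_0(Z_d\cap Q^\circ)$. At most $b_0(Z_d\cap\mathcal W)$ components of $Z_d$ meet $\mathcal W$. Therefore
$$0\le N_\Sigma(Z_d)-\sum_QN_\Sigma(Q)\le b(Z_d\cap\mathcal W).$$
Use this inequality in place of \eqref{e.add}, and the last assertion of Theorem \ref{t.loc} in place of the first. The preceding proof then gives convergence in every $L^p$ to a constant $\nu_\Sigma$ that does not depend on the laws of the coefficients. It is positive by Theorem \ref{t.gw}.
\end{proof}

\section{Proof of Theorem \ref{t.kac}}\label{s.kac}

Let $M=\lceil16n\log(d+1)\rceil$, and put
$$s_k=(1+1/d)(d+1)^{-k/M},\qquad0\le k\le M.$$
The points $\pm(1+1/d-s_k)$ divide $[-1,1]$ symmetrically into $2M$ intervals. Their lengths satisfy
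$$d^{-2}\le s_k-s_{k+1}\le s_{k+1}/(8n).$$
Hence each such interval $[x,x+h]$ has $|x|+8nh\le1+1/d$.

Products of these intervals, taken in all $n+1$ copies of $[-1,1]^n$, decompose $\RP^n$ into $O((\log d)^n)$ boxes. On the polydisc attached to any of these boxes, $|y^\alpha|\le(1+1/d)^d\le e$ for all $|\alpha|\le d$. So Condition {\bf D} holds with $\beta=0$ and $C_0=2$.

Apply Theorem \ref{t.over} with the exponent $A+1$. With probability $1-O(d^{-A})$, every box satisfies $T(\sigma)\ll(\log d)^{2n}$. By \eqref{e.sub}, we then have $b(Z_d)\ll(\log d)^{3n}$. \qed

\end{document}
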